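\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\E{\mathbb E}
\newcommand\Mc{\mathcal M}
\newcommand\Lc{\mathcal L}
\newcommand\Tb{\mathbf T}
\newcommand\x{\mathbf x}
\newcommand\y{\mathbf y}
\newcommand\e{\varepsilon}
\newcommand\vol{\operatorname{vol}}
\newcommand\rk{\operatorname{rk}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Globally coupled quadratic maps with transient turbulence]
{Fully developed turbulence in globally coupled quadratic maps is transient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Kaneko's system of $N$ quadratic maps $1-ax^2$ with mean field coupling of strength $\e$, in the regime of chaotic units and weak coupling known as the turbulent phase. We prove: 1) If the single map is topologically mixing, then for every small $\e>0$ and all large $N$ the system has exponentially many attracting periodic orbits. 2) There is an absolute constant $c>0$ such that, for almost every mixing $a$ close to $2$, every small $\e>0$ and all large $N$, the positive Lyapunov exponents of Lebesgue almost every orbit add up to at most $(\log2-c)N$. Without coupling, the sum per unit comes arbitrarily close to $\log 2$ on sets of such $a$ of positive measure. Hence the entropy per unit in the thermodynamic limit is discontinuous at zero coupling, and Jakobson's invariant measure has no continuation to coupled systems that is uniform in their size.
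\end{abstract}

\maketitle

\section{Introduction}

A system of \emph{globally coupled maps} consists of $N$ copies of a dynamical system, its \emph{units}, which interact only through an average over all of them, the \emph{mean field}. The subject goes back to Kaneko's simulations \cite{K1,K2} of
\begin{equation}\label{eq:model}
x_i(t+1)=(1-\e)f(x_i(t))+\frac\e N\sum_{j=1}^Nf(x_j(t)),\qquad f(x)=1-ax^2 .
\end{equation}
Strong coupling makes the units merge into a few synchronised \emph{clusters}. For chaotic $f$ and weak coupling, Kaneko found instead a \emph{turbulent phase} without clusters, and it was there that he observed his violation of the law of large numbers. This phase is a standard example of \emph{extensive chaos}: nearly all Lyapunov exponents are found to be close to that of a single unit driven by the mean field \cite{TC}.

The rigorous theory deals mainly with uniformly hyperbolic units, see \cite{Jar,Ke1,Ke2} and the survey \cite{Ta}. For expanding units one constructs an absolutely continuous invariant probability measure (a.c.i.m.) for each finite-size system, in a range of couplings independent of $N$, and then lets $N\to\infty$. Bardet, Keller and Zweim\"uller \cite{BKZ} carried this out for fractional linear units, even beyond a bifurcation of the infinite-size system. They also pointed out that Kaneko's own model was out of reach, already for a few units. A single quadratic map has an a.c.i.m.\ for a set of parameters of positive measure, by Jakobson's theorem \cite{Ja,BC}, and there are results for skew products such as \cite{Vi}. We know of no earlier theorem on the typical long-term behaviour of \eqref{eq:model} in the turbulent phase.

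It is natural to hope that the scheme of \cite{BKZ} applies to \eqref{eq:model} after an exclusion of parameters, all the more since periodic windows are expected to become rare in high dimension \cite{ASC}. Some simulations suggest caution. Periodic cluster states were found inside the turbulent phase, along curves of parameters issuing from the windows of $f$ \cite{SK}. Very long transients were found in coupled map lattices \cite{CK} and in the partially ordered phase of \eqref{eq:model} \cite{MM}. The present paper shows that the hope is unfounded. Fix $a$, then any small $\e>0$, and let $N$ be large.
\begin{description}
\item[Periodic attractors] For \emph{every} topologically mixing $f$ there are exponentially many attracting periodic orbits. Their basins meet every cube of a side that tends to zero with $\e$.
\item[Transience] For almost every mixing $a$ near $2$, Lebesgue almost every orbit expands volume at a rate of at most $\log2-c$ per unit, where $c>0$ is an absolute constant.
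\item[Discontinuity] For a set of $a$ of positive measure, the entropy per unit of every a.c.i.m.\ is below the entropy of the uncoupled map by an amount independent of $\e$.
\end{description}

The mechanism is a rare but recurring fluctuation. If most directions are unstable, then the fine structure of the initial condition can act as a control which leads the whole system into a cluster state. The difficulty is that there is no invariant splitting, and that nothing is known about the remaining directions, which close passages to the critical point may have contracted arbitrarily strongly.

Several ingredients are borrowed. Cluster sizes were used as bifurcation parameters in \cite{K1}. The creation of sinks at tangencies is due to Gavrilov and Shilnikov \cite{GaS} and to Newhouse \cite{Ne}. Our volume estimate is in the spirit of \cite{Yom} and rests on a counting theorem of Vershynin \cite{Ve}. The steering of chaotic orbits by small perturbations is familiar from \cite{OGY}.

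Section~\ref{sec:model} contains the precise statements. The periodic attractors are constructed in Section~\ref{sec:sinks}. Section~\ref{sec:volume} reduces the theorem on typical orbits to a control problem, which is solved in Section~\ref{sec:control}. One estimate is deferred to the appendix.

\section{Model and main results}\label{sec:model}

\subsection{The local maps}
Let $X:=[-1,1]$ and $f(x):=1-ax^2$ with $1<a<2$. The \emph{core} of $f$ is $f(X)=[1-a,1]$, and $x_*$ denotes the positive fixed point. Let $\Mc$ be the set of \emph{mixing} parameters, those for which every nondegenerate interval in $X$ is mapped onto the core by some iterate of $f$. For $a\in\Mc$ all cycles are repelling.

A preimage is called \emph{regular} if the derivative of the iterate in question is invertible there. Since all critical points of $f^n$ are turning points, we have for $a\in\Mc$:
\begin{equation}\label{eq:regular}
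\parbox{0.82\linewidth}{For all large $n$, a given nondegenerate interval in $X$ contains a regular $f^n$-preimage of each interior point of the core.}
\end{equation}

\subsection{The finite-size systems}
Put $f_h:=(1-\e)f+\e h$ for $h\in X$. Then \eqref{eq:model} is the map $\Tb=\Tb_N:X^N\to X^N$,
\[
(\Tb\x)_i:=f_{h(\x)}(x_i),\qquad h(\x):=\frac1N\sum_{j=1}^Nf(x_j).
\]

\begin{theo}[\textbf{Periodic attractors at every weak coupling}]\label{th:sinks}
Let $a\in\Mc$ and $r>0$. For every sufficiently small $\e>0$ and all $N\geq N_0(a,\e)$, the map $\Tb_N$ has at least $2^{N/2}$ attracting periodic orbits. They consist of two clusters, their period does not depend on $N$, and the basin of each of them meets every cube of side $r$ in $X^N$.
\end{theo}

By Poincar\'e recurrence, no a.c.i.m.\ of $\Tb_N$ can have such a cube in its support. In \cite{BKZ}, by contrast, the invariant densities are strictly positive for all $N$.

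\subsection{The long-term behaviour of typical orbits}
With $s_i$ denoting singular values, let
\[
\Sigma(\x):=\limsup_{n\to\infty}\frac1n\sum_{i=1}^N\log^+s_i\big(D\Tb^n(\x)\big).
\]
This is the sum of the positive Lyapunov exponents of $\x$ whenever these exist. Our main result needs no assumption on their existence, or on that of a physical measure.

\begin{theo}[\textbf{Transience of fully developed turbulence}]\label{th:main}
There are constants $a_0<2$ and $c>0$ with the following property. Let $a\in\Mc\cap(a_0,2)$ be a Lebesgue density point of $\Mc$. Then, for $0<\e<\e_0(a)$ and $N\geq N_0(a,\e)$,
\[
\Sigma(\x)\leq(\log2-c)N\qquad\text{for Lebesgue almost every }\x\in X^N.
\]
\end{theo}

If $f$ has an a.c.i.m., let $\chi(a)$ be its Lyapunov exponent, which is also its entropy. For $\e=0$ we then have $\Sigma=\chi(a)N$ almost everywhere. This leads to the following consequence.

\begin{theo}[\textbf{From finite to infinite size: an entropy gap}]\label{th:gap}
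There is a set of parameters $a$ of positive Lebesgue measure for which $f$ has an a.c.i.m.\ and the following holds. If $0<\e<\e_0(a)$ and $N\geq N_0(a,\e)$, then $\Sigma\leq(\chi(a)-c/2)N$ almost everywhere, and every a.c.i.m.\ of $\Tb_N$ has entropy at most $(\chi(a)-c/2)N$.
\end{theo}

\begin{proof}
The Benedicks--Carleson parameters have positive measure in every left neighbourhood of $2$. Near $2$ they are mixing, and $\chi(a)\to\log2$ as $a\to2$ along them \cite{BC,You,Fr}. Take those which are density points of $\Mc$ and satisfy $a>a_0$ and $\chi(a)>\log2-c/2$. Now apply Theorem~\ref{th:main} and Ruelle's inequality \cite{Ru}.
\end{proof}

\begin{remark}
For fixed $n$, the matrix $D\Tb^n(\x)$ tends to its uncoupled counterpart as $\e\to0$, uniformly in $N$ and $\x$. So the gap is invisible on any fixed time scale, and it is in this sense that the turbulent state is a transient.
\end{remark}

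\begin{remark}
Our value of $c$ is small and has not been optimised. We do not prove that almost every orbit converges to a periodic one, and we have no useful bounds on $N_0$ or on the length of the transient.
\end{remark}

\section{Proofs: the two-cluster systems}\label{sec:sinks}

In this section $a\in\Mc$ is fixed and $\e>0$ is small. Two clusters of relative sizes $1-m$ and $m$ move under
\[
F_m(x,y):=(f_h(x),f_h(y)),\qquad h=(1-m)f(x)+mf(y).
\]
The Jacobian of $F_m$ is $(1-\e)f'(x)f'(y)$. On the diagonal $\Delta$ the map acts as $f$, whatever $m$, and it fixes $R:=(x_*,x_*)$. The \emph{split multipliers} of a cycle $(x_t,y_t)$ are $\sigma_x:=\prod_t(1-\e)f'(x_t)$ and $\sigma_y:=\prod_t(1-\e)f'(y_t)$. We call the cycle \emph{stable} if its eigenvalues and its split multipliers have modulus less than one.

\begin{prop}[\textbf{Stable two-cluster cycles}]\label{pr:cycle}
For some $m\in(0.4,0.6)$, the map $F_m$ has a stable cycle outside $\Delta$ whose preimages accumulate at $R$.
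\end{prop}

\subsection{A spiral repeller}
The $2$-cycle $\{p,q\}$ of $f$ satisfies $p+q=1/a$ and $f'(p)f'(q)=4(1-a)$. The point $(p,q)$ continues to a repelling fixed point $S_m\notin\Delta$ of $F_m^2$, analytic in $m\in[0,1]$.

Let $\varsigma$ exchange the coordinates. Then $F_{1/2}^2=(\varsigma F_{1/2})^2$, and $\varsigma F_{1/2}$ fixes $S_{1/2}$ with trace $-\e+O(\e^2)$ and determinant $4(a-1)+O(\e)$. Its eigenvalues are thus neither real nor purely imaginary. So the eigenvalues $\mu_m,\bar\mu_m$ of $DF^2_m(S_m)$ are non-real on an interval $J_0\subset(0.4,0.6)$. Their argument is not constant, because $\operatorname{tr}^2/\det$ is analytic on $[0,1]$ and is at least $4$ for the triangular map $F_0$.

Poincar\'e's linearisation theorem gives maps $\psi_m:\C\to\R^2$, jointly real analytic for $m\in J_0$, with $D\psi_m(0)$ invertible and
\[
\psi_m(0)=S_m,\qquad F_m^2(\psi_m(w))=\psi_m(\mu_mw).
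\]
Call $w$ \emph{regular} if $D\psi_m(w)$ is invertible. Define $y_0\in(0,1)$ by $f(y_0)=\sqrt{(2-a)/a}$, so that $f^2(y_0)=-f^2(0)$. We shall use two facts.
\begin{enumerate}[(i)]
\item $S_m$ has regular preimages $S_m^{(n)}$ which tend to $R$ in $C^1$ as functions of $m$.
\item All points in fixed neighbourhoods of $R$, $(0,y_0)$ and $(y_0,0)$ are images of regular points under $\psi_m$.
\end{enumerate}
Indeed, for $\e=0$, \eqref{eq:regular} provides finitely many inverse branches which lead from the points in question into small neighbourhoods of $R$, respectively $(p,q)$. They persist for small $\e$, and are followed by iterates of the contracting local inverse.

\subsection{Active families of arcs}
An analytic family of arcs $\Gamma_m(s)$, with $m$ in an interval $J\subset J_0$, is \emph{active} if some iterate $F_m^k\Gamma_m$ crosses $\Delta$ transversally at $s=s(m)$, and the crossing point is a non-constant analytic function of $m$. This property passes to subintervals.

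\begin{lemma}[\textbf{The critical lines are active}]\label{le:crit}
The arcs $(0,s)$ and $(s,0)$ are active on $J_0$, with $s(m)=y_0+O(\e)$.
\end{lemma}

\begin{proof}
By the choice of $y_0$, the arc $F_m^2(0,s)$ crosses the antidiagonal transversally at a point $(-d,d)$ with $d=d(m)$ close to $a-1$. The next iterate crosses $\Delta$ at $(f(d),f(d))$. The point $(x_1,y_1):=F_m(0,s(m))$ satisfies
\begin{gather*}
(1-\e)f(x_1)=-d-\e(2m-1)d,\qquad (1-\e)f(y_1)=d-\e(2m-1)d,\\
(1-\e+\e m)x_1-\e my_1=1-\e .
\end{gather*}
If $d$ were constant, $x_1^2$ and $y_1^2$ would be non-constant affine functions of $m$ with different zeroes, so that $x_1y_1$ would not be a rational function. Squaring the last equation shows that it would be. The other arc is treated by exchanging $m$ and $1-m$.
\end{proof}

An arc is called \emph{curved} if it is the $\psi_m$-image of an arc of regular points which has non-zero curvature.

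\begin{lemma}[\textbf{Active families sweep the plane}]\label{le:sweep}
Let $\Gamma$ be active on $J$.
\begin{enumerate}[a)]
\item Let $\Theta$ be a non-empty open set of real directions in $\C$. There are $k$ and a point $(s_0,m_0)$ with $m_0\in J$, arbitrarily close to the curve $s=s(m)$, near which $F_m^k\Gamma_m(s)=\psi_m(\Xi(s,m))$. Here $\Xi$ is a local diffeomorphism vanishing at $(s_0,m_0)$, and the directions of $\mu_{m_0}^l\partial_s\Xi(s_0,m_0)$, $l\to\infty$, have at least two limit points in $\Theta$.
\item Let $\{g_m=0\}$, with $dg_m\neq0$, be an analytic family of curved arcs. For some $k$, the function $g(s,m):=g_m(F_m^k\Gamma_m(s))$ has a zero with $m\in J$ and $\partial_sg\neq0$. For some other $k$, it has a zero with $m\in J$, $\partial_sg=0$ and $\partial_s^2g\cdot\partial_mg\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
a) Shrink $J$ so that the crossing point has non-zero speed and $\arg\mu_m/\pi$ avoids the rationals with small denominator. The latter ensures the assertion on directions. By \eqref{eq:regular}, for some $m\in J$ the crossing point is a regular preimage of $R$. There, a suitable iterate $\widetilde\Gamma(s,m)$ of $\Gamma$ takes the value $R$. It is a local diffeomorphism in $(s,m)$, since $\partial_s\widetilde\Gamma$ is transverse to $\Delta$, while the derivative along $s=s(m)$ is non-zero and tangent to $\Delta$. By (i), $\widetilde\Gamma(s,m)-S_m^{(n)}$ has a nondegenerate zero $(s_0,m_0)$ nearby if $n$ is large. Iterate up to $S_m$ and apply the local inverse of $\psi_m$.

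b) Let $e\in\C$ represent one of the limit directions in a). Along a subsequence of $l$, rescale $(s-s_0,m-m_0)$ linearly, by factors of order $|\mu_{m_0}|^l$, into variables $(u,r)$, where $r$ depends on $m$ only. Since $l|\mu_{m_0}|^{-l}\to0$, this can be done in such a way that
\begin{equation}\label{eq:lines}
F_m^{k+2l}\Gamma_m(s)=\psi_m(\mu_m^l\Xi(s,m))\longrightarrow\psi_{m_0}(e(u+ir))
\end{equation}
locally uniformly on $\R^2$, with all derivatives. The lines $u\mapsto e(u+ir)$ cross the lifted arc transversally if $e$ is not tangent to it. They pass through a quadratic tangency with non-zero speed if $e$ is tangent to it at an interior point. For small $J$, each of these conditions holds on an open set $\Theta$ independent of $m_0$. Both kinds of zero persist for large $l$.
\end{proof}

\subsection{Critical saddles and sinks}

\begin{lemma}[\textbf{Saddles on a critical line}]\label{le:saddle}
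Every interval $J\subset J_0$ has an open subinterval carrying an analytic family of periodic saddles $P_m$ such that the unstable manifolds are active, the local stable manifolds are curved, and $P_m\in\{x=0\}\setminus\Delta$ for some $m$. The same holds with $\{y=0\}$.
\end{lemma}

\begin{proof}
Fix $m\in J$ and, by (ii), a regular $w_*$ with $\psi_m(w_*)=(0,s(m))$. We first find an open set $\Theta$ of directions $e$ such that $D\psi_m(w_*)e$ is not horizontal, and the image of the line $w_*+\R e$ crosses $\Delta$ transversally at two regular points.

By (ii), $\psi_m^{-1}\Delta$ contains an arc $\alpha$ of regular points. It does not lie in a line through $0$, for otherwise $S_m\in\Delta$ by analyticity. So we may assume that $\alpha$ is transverse to such lines. The arcs $\mu_m^j\alpha$ lie in $\psi_m^{-1}\Delta$, and each has only finitely many non-regular points. For large $j$ they are transverse to the lines through $w_*$, and are seen from $w_*$ under angles bounded away from zero. Two disjoint ones therefore share an open set of directions. This gives $\Theta$. After shrinking it, its properties persist under small changes of $w_*$ and $m$.

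Apply Lemma~\ref{le:sweep}a) to the arc $(0,s)$ on a small interval around $m$. Let $w_0$ be the point near $w_*$ with $\psi_{m_0}(w_0)=(0,s_0)$. By \eqref{eq:lines}, for large $l$ in the subsequence there is a fixed point $P=(0,s_l)$ of $F_{m_l}^{k+2l}$, and $(s_l,m_l)\to(s_0,m_0)$.

The orbit which leads from $(0,s_0)$ to $S_{m_0}$ is critical only at its first point. Hence $\Xi$ extends to a function $\Xi(x^2,y,m)$ with linearly independent derivatives in $x^2$ and $y$. Put $Z:=|\mu_{m_0}|^l$. Passing to a subsequence, let $A,e,B$ be the limits of $\mu_{m_0}^l/Z$ times the derivatives of $\Xi$ in $x^2,y,m$ at $(0,s_0,m_0)$. Neither $A$ nor $B$ is a real multiple of $e$. For $m=m_l+\rho/Z^2$, Taylor expansion gives
\begin{equation}\label{eq:zoom}
F_m^{k+2l}\Big(P+\frac{(\xi,\eta)}Z\Big)=\Phi_l(\eta)+\frac{D\psi_{m_0}(w_0+e\eta)(A\xi^2+B\rho)+o(1)}Z ,
\end{equation}
where $\Phi_l(0)=P$ and $\Phi_l(\eta)\to\psi_{m_0}(w_0+e\eta)$. All limits in this proof are uniform on complex neighbourhoods of compact real sets, so that they may be differentiated.

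Let $L_2$ be the second row of $D\psi_{m_0}(w_0)$, so that $L_2e\neq0$. For $\eta=O(1/Z)$, write the image in \eqref{eq:zoom} as $P+(\xi',\eta')/Z$ and solve for $\eta$ and $\xi'$. With suitable constants $c_i$,
\begin{equation}\label{eq:cross}
Z\eta=\frac{\eta'-L_2(A\xi^2+B\rho)}{L_2e}+o(1),\qquad
\xi'=c_1\eta'+c_2\xi^2+c_3\rho+o(1).
\end{equation}
For small $\xi$ and $\rho$, the map $(\xi,\eta')\mapsto(\xi',\eta)$ is a contraction in a suitable norm. So $P$ continues to a saddle $P_m$, whose invariant manifolds are given by the graph transform, uniformly in $l$.

The stable manifold is symmetric in $x$, and $\eta'=O(1/Z)$ on it. For $\rho=0$ it is therefore
\[
y=s_l-\big(L_2A/L_2e+o(1)\big)x^2+\dots .
\]
Only one value of $L_2A/L_2e$ makes the curvature of its lift tend to zero. The number $A/e$ is non-real and the same for both available directions $e$, so these directions give different values of $L_2A/L_2e$. We choose one for which the stable manifold is curved.

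By \eqref{eq:cross}, over any bounded range of $\eta$ the unstable manifold contains a graph $\xi=c_1\eta+\xi_*(\rho)+o(1)$, where $\xi_*=c_2\xi_*^2+c_3\rho$ and $\xi_*(0)=0$. Its image under \eqref{eq:zoom} crosses $\Delta$ transversally near two different values of $\eta$, by the choice of $\Theta$. At $\rho=0$, the $\rho$-derivative of this image, multiplied by $Z$, tends to
\[
D\psi_{m_0}(w_0+e\eta)\big(B+2c_1\xi_*'(0)\eta A\big).
\]
The vector in brackets is a real multiple of $e$ for at most one $\eta$. Hence one of the two crossing points moves with $m$.
\end{proof}

We can now give the

\begin{proof}[Proof of Proposition~\ref{pr:cycle}]
We shrink the parameter interval repeatedly. Take saddles $P$ from Lemma~\ref{le:saddle} for $\{x=0\}$, so close to that line that $\sigma_x(P)$ and the Jacobian of the cycle have modulus less than $1/2$. On a subinterval take saddles $P'$ for $\{y=0\}$, and fix $j$ with $|\sigma_x(P)^j\sigma_x(P')|<1/2$. Near the parameter where $\sigma_y(P')=0$ we also have $|\sigma_y(P)^j\sigma_y(P')|<1/2$, and the Jacobian of the cycle of $P'$ has modulus less than $1/2$.

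By Lemma~\ref{le:sweep}b), on a further subinterval there is a transverse connection from $P$ to $P'$. For some parameter in it there is a tangent connection from $P'$ to $P$, described by a function $g$ with $g=\partial_sg=0$ and $\partial_s^2g\cdot\partial_mg\neq0$.

Consider periodic orbits which follow these two connections and spend $jn$ periods near $P$ and $n$ periods near $P'$. Their Jacobians and split multipliers tend to zero as $n\to\infty$. To find them, use local coordinates at each saddle whose axes are the invariant manifolds. An orbit segment of given length near the saddle is determined, analytically, by $m$, its initial stable coordinate and its final unstable coordinate. The other two coordinates of its endpoints tend to zero with all derivatives as the length grows. (This is the boundary value problem of \cite{Sh}. It is solved by a contraction and does not need invertibility.) Matching along the connections gives four equations for four unknowns and $m$. The implicit function theorem eliminates three unknowns and leaves one equation $g^{(n)}(s,m)=0$, where $g^{(n)}\to g$ in $C^2$.

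For large $n$ the solution curve has a quadratic fold over the $m$-axis. On one side of the fold parameter there is no periodic orbit nearby, and on the other side there are two. These two do not have the eigenvalue $1$, since a periodic tangent vector would solve the linearised equations, whereas $\partial_sg^{(n)}\neq0$. Their fixed point indices are therefore $+1$ and $-1$. The orbit at the fold does not persist, so its eigenvalues are $1$ and its small Jacobian. Close to the fold, the orbit of index $+1$ thus has one eigenvalue slightly below $1$ and one near $0$. It is stable.

This cycle passes close to $P$, so it lies in $\psi_m(\C)\setminus\Delta$. Its preimages accumulate at $S_m$ and hence, by (i), at $R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:sinks}]
The cycle persists, within $\psi_m(\C)$, on an interval of values of $m$, which contains a fraction $k/N$ if $N$ is large. Each division of the units into clusters of sizes $N-k$ and $k$ gives a periodic orbit of $\Tb_N$, and there are at least $\frac12\binom Nk\geq2^{N/2}$ divisions. The derivative acts as $DF_m$ on vectors that are constant on both clusters. Over one period, it multiplies vectors with zero sum supported on one cluster by $\sigma_x$ or $\sigma_y$. So the orbit is attracting.

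It has preimages arbitrarily close to $(x_*,\dots,x_*)$. By \eqref{eq:regular}, fix $n$ such that the regular $f^n$-preimages of $x_*$ are $r/4$-dense in $X$. Since $h(\x)$ is the average of the coordinates of $\Tb\x$, a configuration is pulled back by applying an inverse branch of one and the same $f_h$ to each unit. For small $\e$ we can therefore pull back $n$ times so that each unit arrives within $r/4$ of any prescribed one of these preimages.
\end{proof}

\section{Proofs: volume growth along typical orbits}\label{sec:volume}

From now on $a$ is as in Theorem~\ref{th:main}, and
\[
\lambda:=3/2,\qquad\gamma:=10^{-4},\qquad c:=\gamma/4 .
\]
What matters about $\lambda$ is that $\lambda<2<\lambda^2$. We write $|\cdot|$ for the maximum norm and $\bar x$ for the average of the coordinates of $\x$. Constants $C$ depend on $a$ only. The coupling $\e$ is small in terms of $a$, and $N$ is large in terms of $a$ and $\e$.

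\subsection{The trap}
Fix $m$ and a point $z_0$ of the cycle from Proposition~\ref{pr:cycle}. For $z=(\xi,\eta)$, let $U_z(\tau)$ be the open set of those $\x\in\R^N$ which admit disjoint sets $G_1,G_2$ of more than $(1-m-\tau)N$ and $(m-\tau)N$ units, with $|x_i-\xi|<\tau$ on $G_1$ and $|x_i-\eta|<\tau$ on $G_2$. For $z\in X^2$ we clearly have
\begin{equation}\label{eq:Ucont}
\Tb(U_z(\tau)\cap X^N)\subset U_{F_mz}(C\tau).
\end{equation}

\begin{lemma}[\textbf{Small growth in the trap}]\label{le:trap}
There is $\tau>0$, independent of $N$, such that $\Sigma(\x)\leq(\log2-c)N$ for every $\x\in X^N$ whose orbit enters $U_{z_0}(\tau)$.
\end{lemma}

\begin{proof}
Write the deviation of a unit $i\in G_\nu$ from the cycle as $u_\nu+d_i$, where $u_\nu$ is the average deviation in $G_\nu$. Let $D$ be the largest of these deviations. One step multiplies $(u_1,u_2)$ by $DF_m$ and $d_i$ by $(1-\e)f'$, both evaluated on the cycle, up to errors $O(D^2+\tau)$. The linear part decays exponentially, uniformly in $N$. So for small $\tau$ we have $D=O(\tau)$ forever, and the product of the factors $(1-\e)f'(x_i)$ over each period has modulus less than one for $i\in G_1\cup G_2$.

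The matrix $D\Tb$ has Euclidean norm at most $4$ and differs from $\operatorname{diag}((1-\e)f'(x_i))$ by a matrix of rank at most one. If $p$ is the period, $D\Tb^p$ therefore has at most $2\tau N+p$ singular values larger than one. As $\sum\log^+s_i$ is subadditive, $\Sigma\leq(2\tau N+p)\log4$.
\end{proof}

We fix this $\tau$ and put $U:=U_{z_0}(\tau/2)$.

\subsection{Pseudo-orbits}
Let $b>1$ solve $f(b)=-b$, and let $X':=[-\frac{1+b}2,\frac{1+b}2]$. The cubes $[-b,b]^N$ and $X'^N$ are invariant, and a fixed iterate of $\Tb$ maps the latter into $X^N$. The components of $\Tb^n$ are polynomials of degree at most $2^n$, bounded by $b$ on $[-b,b]^N$. Bernstein's inequality, applied on line segments, yields
\begin{equation}\label{eq:Bern}
|D\Tb^n(\x)v|\leq M2^n|v|\quad\text{for }\x\in X'^N,\qquad M:=2b/(b-1).
\end{equation}
By telescoping, any sequence $\y(t)$ in $X'^N$ satisfies
\begin{equation}\label{eq:pseudo}
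|\Tb^{n-s}\y(s)-\y(n)|\leq M\sum_{s\leq t<n}2^{n-t}e_t,\qquad e_t:=|\Tb\y(t)-\y(t+1)| .
\end{equation}
The same holds for approximate orbits of $D\Tb$ along a true orbit.

For $\x\in X'^N$ write $v(t):=D\Tb^t(\x)v$, and let $A_n(\x)$ be the unit ball of the norm
\[
\|v\|_{\x,n}:=\max_{0\leq t\leq n}\lambda^{n-t}|v(t)| .
\]

\begin{lemma}[\textbf{Linear approximation}]\label{le:lin}
There is $r_0=r_0(a)\in(0,1)$ such that, for $\x\in X^N$, $v\in r_0A_n(\x)$, $w\in\R^N$ and $0\leq t\leq n$,
\begin{align}
|\Tb^t(\x+v)-\Tb^t\x-v(t)|&\leq C\|v\|_{\x,n}^2\lambda^{2(t-n)},\label{eq:lin1}\\
|D\Tb^t(\x+v)w-w(t)|&\leq C\|v\|_{\x,n}\|w\|_{\x,n}\lambda^{2(t-n)},\label{eq:lin2}
\end{align}
where $Cr_0\leq1/2$. In particular $\frac12A_n(\x)\subset A_n(\x+v)\subset2A_n(\x)$.
\end{lemma}

\begin{proof}
The sequence $\Tb^t\x+v(t)$ lies in $X'^N$ and has errors $e_t\leq2|v(t)|^2$. Since $\lambda^2>2$, the sum in \eqref{eq:pseudo} is geometric and gives \eqref{eq:lin1}. Next, $w(t)$ is an approximate orbit of $D\Tb$ along the orbit of $\x+v$, with errors at most $4|\Tb^t(\x+v)-\Tb^t\x|\,|w(t)|$. The same summation gives \eqref{eq:lin2}.
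\end{proof}

\subsection{Wide times}
Fix an integer $L$ with $\log(12M)\leq\gamma L(\log\frac43-\frac14)$, and put $Q:=M(4/3)^L$. Call $n$ a \emph{wide time} for $\x$ if the projection of $D\Tb^n(\x)A_n(\x)$ to some set $G$ of at least $(1-\gamma)N$ coordinates contains $[-1/Q,1/Q]^G$.

\begin{lemma}[\textbf{Fast growth forces wide times}]\label{le:wide}
If $\x$ has only finitely many wide times, then $\Sigma(\x)\leq(\log2-c)N$.
\end{lemma}

\begin{proof}
We use the following theorem from \cite[\S2]{Ve}. The number of integer points in a convex set is at most the total number of unit lattice cubes contained in its $2^N$ coordinate projections, where the projection to no coordinate counts as one.

Suppose $n$ is not wide, and let $K:=Q\,D\Tb^n(\x)A_n+[-\frac12,\frac12]^N$. If a projection of $K$ contains a cube of side $3$, then, by symmetry and convexity, the same projection of $Q\,D\Tb^n(\x)A_n$ contains the centred cube of side $2$. So it has fewer than $(1-\gamma)N$ coordinates. Applying the theorem to the $3^N$ cosets of $3\Z^N$, we see that $K$ contains at most $6^NQ^{(1-\gamma)N}$ integer points. Hence $D\Tb^n(\x)A_n$ is covered by that many cubes of side $1/Q$.

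Let $A'$ be the part of $A_n$ which is mapped into one of these cubes, chosen to have maximal volume, and let $v_0\in A'$. Every $v\in\frac12(A'-v_0)$ lies in $A_n$ and has $|v(n)|\leq1/Q$. By \eqref{eq:Bern} and the choice of $Q$, it follows that $\lambda^{-L}v\in A_{n+L}$. Thus
\[
\vol A_{n+L}\geq(12\lambda^LQ^{1-\gamma})^{-N}\vol A_n\geq e^{-(\log2-c)NL}\vol A_n .
\]
On the other hand, $A_n\subset\{|v|\leq1,\ |v(n)|\leq1\}$, and the volume of this set is at most $\mathrm{const}_N\cdot\prod_i\max(1,s_i(D\Tb^n(\x)))^{-1}$. The lemma follows.
\end{proof}

\subsection{Unstable sets}
Let $(\x(t))_{t\in\Z}$ be a full orbit in $X^N$. A \emph{fast vector} along it is a sequence $v$ with $v(t+1)=D\Tb(\x(t))v(t)$ and
\[
\|v\|:=\sup_{t\leq0}\lambda^{-t}|v(t)|<\infty .
\]
The proof of Lemma~\ref{le:lin}, started at time $-\infty$, has the following consequences.
\begin{enumerate}[(U1)]
\item The limit $\Psi(v)(t):=\lim_{s\to-\infty}\Tb^{t-s}(\x(s)+v(s))$ exists, uniformly over all full orbits and bounded $\|v\|$. It is the unique full orbit in $X^N$ which equals $\x(t)+v(t)+O(\lambda^{2t})$ as $t\to-\infty$. If $\|v\|\leq r_0$, the error is at most $C\|v\|^2\lambda^{2t}$ for $t\leq0$.
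\item Each fast vector $w$ has a unique \emph{transport} $w'$, a fast vector along $\Psi(v)$ with $w'(t)=w(t)+O(\lambda^{2t})$. It depends linearly on $w$. If $\|v\|\leq r_0$, then $|w'(0)-w(0)|\leq C\|v\|\|w\|$.
\item The orbit $\Psi(w')$, formed with the base orbit $\Psi(v)$, equals $\Psi(v+w)$.
\end{enumerate}
Uniqueness holds by \eqref{eq:Bern}, because $2^{-t}\lambda^{2t}\to0$ as $t\to-\infty$, and it implies (U3).

Call a finite-dimensional space $E$ of fast vectors \emph{safe} if no orbit $\Psi(v)$, $v\in E$, ever visits $U$. By (U3), the transport of a safe space to any of these orbits is safe. Call $E$ \emph{wide} if there is a set $G$ of at least $(1-\gamma)N$ units such that each $s\in\R^G$ is the restriction of $v(0)$ for some $v\in E$ with $\|v\|\leq Q|s|$. The next section is devoted to

\begin{prop}[\textbf{Wide unstable sets reach the trap}]\label{pr:control}
For $0<\e<\e_0(a)$ and $N\geq N_0(a,\e)$, no space of fast vectors is both wide and safe.
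\end{prop}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Fix $N$. We claim that there is an integer $j$ such that, whenever $n\geq j$ is a wide time for $\x\in X^N$,
\begin{equation}\label{eq:hazard}
\vol\{v\in jA_n(\x):\Tb^t(\x+v)\in U\text{ for some }t\leq n+j\}\geq\vol A_n(\x)/j .
\end{equation}
Otherwise take a counterexample $(\x_j,n_j)$ for each $j$. By Auerbach's lemma there are linear isomorphisms $\Phi_j$ with $[-\frac1N,\frac1N]^N\subset\Phi_j^{-1}A_{n_j}(\x_j)\subset[-1,1]^N$. Along a subsequence, $\Tb^{n_j+t}\x_j$ converges for each $t\in\Z$, and $D\Tb^{n_j+t}(\x_j)\Phi_ju$ converges to a fast vector $v^u(t)$ along the limit orbit. The space $\{v^u:u\in\R^N\}$ is wide. By Proposition~\ref{pr:control}, $\Psi(v^u)(t)\in U$ for some $u$ and $t$. Now \eqref{eq:lin1}, \eqref{eq:Bern} and (U1) show that
\[
\Tb^{n_j+t}(\x_j+\Phi_ju)\longrightarrow\Psi(v^u)(t)
\]
locally uniformly in $u$. So for large $j$ the left-hand side lies in $U$ for all $u$ in a fixed ball. This contradicts the choice of $(\x_j,n_j)$.

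Let $r:=\min(r_0,\tau/5)$, and fix $k$ with $j\lambda^{-k}\leq r$. For large $n$ write $A:=A_{n-k}$. Then $jA_n\subset rA$, and $A\subset M2^kA_n$ by \eqref{eq:Bern}. Let $W_n$ be the set of $\x\in X^N$ which never enter $U_{z_0}(\tau)$ and for which $n$ is wide. Let $H_n$ be the set of points of $X'^N$ whose first visit to $U$ occurs at a time in $(n-k,n+j]$.

If $\x\in W_n$ and $v\in rA(\x)$, then by \eqref{eq:lin1} the orbits of $\x$ and $\x+v$ are closer than $\tau/2$ up to time $n-k$. So $\x+v$ has not visited $U$ by then. Hence \eqref{eq:hazard} gives, with $\kappa>0$ independent of $n$,
\[
\kappa\vol W_n\leq\int_{W_n}\int_{H_n}\frac{1_{\{\y-\x\in rA(\x)\}}}{\vol A(\x)}\,d\y\,d\x\leq4^N\vol H_n .
\]
For the second inequality integrate over $\x$ first: by Lemma~\ref{le:lin}, the pairs which contribute have $\x-\y\in2A(\y)$ and $\vol A(\x)\geq2^{-N}\vol A(\y)$.

A point belongs to at most $j+k$ of the sets $H_n$, so $\sum_n\vol W_n<\infty$. By the Borel--Cantelli lemma, almost every $\x$ either enters $U_{z_0}(\tau)$ or has only finitely many wide times. Lemmas~\ref{le:trap} and~\ref{le:wide} complete the proof.
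\end{proof}

\section{Proofs: steering the system into the trap}\label{sec:control}

We prove Proposition~\ref{pr:control} by contradiction. Starting from a wide safe space, we first gather most units in one cluster, and then remove all linear relations between most of its members. Finally we use these units to control the mean field, and through it all the others.

\subsection{Parked clusters}
A \emph{forcing} is a sequence $h=(h_t)$ in $X$, and an \emph{$h$-orbit} is a solution of $y(t+1)=f_{h_t}(y(t))$. In an orbit of $\Tb$ every unit follows an $h$-orbit, with $h_t=\bar x(t+1)$. Conversely, if all units of a sequence $\y(t)$ follow $h$-orbits, then
\begin{equation}\label{eq:defect}
|\Tb\y(t)-\y(t+1)|=\frac\e{1-\e}\,|\bar y(t+1)-h_t| .
\end{equation}

Let $\iota_h^+$ and $\iota_h^-$ be the positive and the negative inverse branch of $f_h$. For $a_0$ close to $2$ we have $\lambda<|f'(x_*)|<2$. Fix a small closed interval $V\subset[0.4,0.6]$ centred at $x_*$ such that, for small $\e$, $\iota_h^+V\subset V$ and $\lambda\leq|f_h'|\leq2$ on the complex disc with diameter $V$.

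For each forcing exactly one $h$-orbit $\zeta_t(h)$ stays in $V$ for all later times. We call it \emph{parked}. It equals $x_*+O(\e)$ and is continuous in $h$ for the product topology. Since $f$ has no $2$-cycle in $[0,1]$, the compositions $\iota^+_{h_0}\circ\dots\circ\iota^+_{h_{n-1}}$ converge to $\zeta_0(h)$ on any given compact part of the open core, uniformly in $h$ and in small $\e$.

Let $\R^G_0$ be the space of vectors with support in $G$ and sum zero. If the units in $G$ coincide, then $D\Tb$ acts on $\R^G_0$ as a scalar. Suppose that along a full orbit they are parked at all times, at positions $z(t)$. Then each $v\in\R_0^G$ defines a fast vector $\Lambda_tv$ of norm $|v|$, where $\Lambda_0=1$ and $\Lambda_{t+1}=(1-\e)f'(z(t))\Lambda_t$. A \emph{cluster state} $(G,E)$ is such an orbit together with a safe subspace $E\subset\R_0^G$.

\begin{lemma}[\textbf{Passing to a cluster state}]\label{le:limit}
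Suppose that along a full orbit the units in $G$ are parked from time $t_0$ on, and that a subspace $E\subset\R_0^G$ consists of values at time $t_0$ of vectors from a safe space. Then there is a cluster state $(G,E)$.
\end{lemma}

\begin{proof}
Shift time by $t_j\to\infty$ in such a way that the orbits converge. For $v\in E$, shift the corresponding fast vector and rescale it to have the value $v$ at time $0$. The norms stay bounded, because the parked multipliers have modulus at least $\lambda$. By the uniformity in (U1), the orbits given by $\Psi$ converge. Their limit avoids the open set $U$.
\end{proof}

\begin{lemma}[\textbf{Opening a cluster}]\label{le:open}
There is $\delta=\delta(a)>0$ with the following property. In a cluster state, let $v\in E$ with $|v|\leq2\delta/\gamma$, and let $h$ be the forcing of $\Psi(v)$. There are $h$-orbits $\varphi_t(s)$, $|s|\leq2\delta/\gamma$, continuous in $v$, such that for $t\leq0$ and $i\in G$,
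\[
\Psi(v)_i(t)=\varphi_t(v_i),\qquad\varphi_t(s)=z(t)+\Lambda_ts+O(\lambda^{2t}),\qquad|\varphi_t''|\leq C\lambda^{2t}.
\]
Moreover $|\varphi_0'-1|\leq1/2$, and $\varphi_0([-\delta,\delta])\supset V_\delta:=[x_*-\delta/2,x_*+\delta/2]$.
\end{lemma}

\begin{proof}
Put $r:=4\delta/\gamma$. Since $v$ has sum zero, (U1) shows that $h_t$ differs from the forcing of the cluster state by at most $Cr^2\lambda^{2t}$ for $t<0$. For complex $|s|\leq r$, the sequence $z(t)+\Lambda_ts$ is thus an approximate $h$-orbit with errors at most $Cr^2\lambda^{2t}$. As $|f_h'|\leq2$ near $x_*$, the summation used for (U1) gives a unique $h$-orbit $\varphi_t(s)$ at distance $O(\lambda^{2t})$ from it. It is holomorphic in $s$, and the distance is at most $Cr^2\lambda^{2t}$. Uniqueness gives $\Psi(v)_i=\varphi(v_i)$. The other assertions follow from Cauchy's estimates if $\delta$, and then $\e$, are small.
\end{proof}

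\subsection{Creating a free cluster}

\begin{lemma}[\textbf{Gathering the units}]\label{le:gather}
If a wide safe space exists, then there is a cluster state $(G,E)$ with $\dim E\geq(1-3\gamma)N$.
\end{lemma}

\begin{proof}
Let $G$ be as in the definition of a wide space. Choose $\delta_0=\delta_0(a)>0$ with $Q\delta_0\leq r_0$ and $CQ^2\delta_0\leq1/2$, where $C$ is the constant in (U1) and (U2). Multilinear interpolation from the vertices gives a continuous map $s\mapsto v_s$ from $[-\delta_0,\delta_0]^G$ to the safe space, with $v_s(0)|_G=s$ and $\|v_s\|\leq Q\delta_0$.

By \eqref{eq:regular}, fix $n_0=n_0(a)$ such that the regular $f^{n_0}$-preimages of $x_*$ are $\delta_0/4$-dense in $X$. For small $\e$, each $i\in G$ then has a point $p_i(h)$ within $\delta_0/2$ of $x_i(0)$, continuous in $h$, whose $h$-orbit avoids $0$ and is parked from time $n_0$ on. Let $h(s)$ be the forcing of $\Psi(v_s)$. By (U1),
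\[
s\mapsto\big(s_i+p_i(h(s))-\Psi(v_s)_i(0)\big)_{i\in G}
\]
maps $[-\delta_0,\delta_0]^G$ to itself. At a fixed point, which exists by Brouwer's theorem, all units of $G$ in the orbit $\Psi(v_s)$ are parked from time $n_0$ on.

Transport the safe space to this orbit. By (U2), each $s'\in\R^G$ lies within $|s'|/2$ of some $w'(0)|_G$. So the values $w'(0)$ form a space of dimension at least $|G|$. Impose the conditions $w'_i(0)=0$ for $i\notin G$, and require that the differential of the mean field vanish on $w'(t)$ for $0\leq t\leq n_0$. This leaves dimension at least $(1-2\gamma)N-n_0-1$. Up to time $n_0$ the remaining vectors evolve coordinatewise, with non-zero factors, and $w'(n_0)\in\R^G_0$. Apply Lemma~\ref{le:limit}.
\end{proof}

The space $E$ may still be defined by an extensive number of linear relations, about which we know nothing. We remove them by sending some units exactly through the critical point.

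\begin{lemma}[\textbf{Removing the relations}]\label{le:free}
If a wide safe space exists, then there is a cluster state $(G,\R^G_0)$ with $|G|\geq(1-10\gamma)N$.
\end{lemma}

\begin{proof}
Let $(G_0,E)$ be given by Lemma~\ref{le:gather}, and let $u$ be a vertex of the polytope $E\cap[-1/\gamma,1]^{G_0}$. At least $\dim E$ of its coordinates equal $1$ or $-1/\gamma$. Since its sum is zero, at most $\gamma N$ equal $-1/\gamma$. So $G_1:=\{i:u_i=1\}$ has at least $(1-4\gamma)N$ elements.

Write $E$ as the kernel of a matrix with columns indexed by $G_0$ and of rank at most $3\gamma N$. Let $\rk A$ be the rank of the columns in $A$. Choose $G_2\subset G_1$ to maximise $|G_2|-2\rk G_2$. Then
\[
|G_2\setminus A|\geq2(\rk G_2-\rk A)\quad\text{for all }A\subset G_2 .
\]
By Edmonds' base packing theorem \cite{Ed}, this is precisely the condition for the columns in $G_2$ to contain two disjoint bases $B,B'$ of their span. Put $G:=G_2\setminus(B\cup B')$. Then $|G|\geq|G_1|-2\rk G_1\geq(1-10\gamma)N$.

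Since $B'$ spans, there is $w\in E$ supported on $B\cup B'$ with $w=1$ on $B$. Consider $v=su+rw$ with $|s|\leq\delta$ and $|r|\leq\delta/(\gamma|w|)$. It equals $s$ on $G$ and $s+r$ on $B$. With $h$ and $\varphi$ from Lemma~\ref{le:open}, define $(s',r')$ by
\[
\varphi_0(s')=\zeta_0(h),\qquad\varphi_0(s'+r')=\iota^+_{h_0}\circ\dots\circ\iota^+_{h_{n-1}}(0).
\]
For large $n$, which may depend on $w$, this is a continuous map of the rectangle to itself. At a fixed point, the cluster $G$ in $\Psi(v)$ is parked for $t\geq0$, and the cluster $B$ is at $0$ at time $n$.

Since $B$ spans, any $\tilde v\in\R^G_0$ can be completed to $\tilde v+\tilde w\in E$ with $\tilde w$ supported on $B$. Necessarily $\tilde w\in\R^B_0$. The transport of this vector to $\Psi(v)$ is $\varphi_t'(s)\tilde v+\varphi_t'(s+r)\tilde w$. For $t>n$ the second factor vanishes and the first does not. So Lemma~\ref{le:limit} applies to the whole of $\R_0^G$.
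\end{proof}

\subsection{Controlling the mean field}
Let $I:=(0.005,0.007)$. We first show that a forcing with values in $I$ can collect any population.

\begin{lemma}[\textbf{Steering by a common forcing}]\label{le:steer}
Given $z\in V$ and $\rho>0$, there is $n_2$ with the following property. For each probability measure $\nu$ on $X$, some composition of at most $n_2$ maps $f_h$, $h\in I$, sends more than $1-\rho$ of the mass of $\nu$ into $(z-\rho,z+\rho)$.
\end{lemma}

\begin{proof}
The map $f_h$ is linearly conjugate to the quadratic map with parameter $a(1-\e)(1-\e+\e h)$. For $h\in I$ these parameters fill an interval whose length and distance from $a$ are both of order $\e$. Since $a$ is a density point of $\Mc$, for small $\e$ there is $h'\in I$ such that $f_{h'}$ is mixing. By density of hyperbolicity \cite{GrS,Ly}, there is $h''\in I$ such that $f_{h''}$ has an attracting cycle, and this cycle attracts almost every point of $X$.

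Let $x,y\in X$. For large $n$, the point $f_{h'}^nf_h(x)$ sweeps out the core of $f_{h'}$ as $h$ runs through $I$, while $f_{h'}^nf_h(y)$ stays in that core. Hence $x$ can be sent to $z$ and, by the intermediate value theorem, $x$ and $y$ can be merged. So some composition sends the entire cycle of $f_{h''}$ to $z$.

By Fubini's theorem there is $h\in I$ such that $f_h$ maps $\nu$-almost every point into the basin of that cycle. Apply $f_h$, then a high iterate of $f_{h''}$, and then the composition just found. The required property is weakly open in $\nu$, so compactness gives a uniform bound $n_2$.
\end{proof}

The free units must produce this forcing without disturbing the others beforehand. Indeed, by \eqref{eq:Bern} an error made $k$ steps earlier may be amplified by $2^k$. We therefore need populations whose distribution forgets its future at a rate faster than $2^{-k}$.

Let $\ell:=50$. Suppose we are given a forcing $h$, probabilities $q_t$, a terminal time $n$ and a random point $y(n)\in[0.4,0.6]$. Independently of $y(n)$, choose a phase $\omega$ uniformly modulo $2\ell$ and then independent signs. The sign at time $t$ is $+$ with probability $1$ if $t\equiv\omega$, with probability $q_t$ if $t\equiv\omega+\ell$, and with probability $1/2$ otherwise. We call $y(t):=\iota_{h_t}^\pm(y(t+1))$, $t<n$, a \emph{backward process}.

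\begin{lemma}[\textbf{Control without anticipation}]\label{le:process}
There is a compact interval $Y\subset(-1,1)$ such that the following holds for $(a,\e)$ close to $(2,0)$.
\begin{enumerate}[a)]
\item All backward processes are well defined and stay in $Y$.
\item Let $t\leq n-\ell$ and let $q_s$, $s>t$, be given. Then $\E y(t)$ takes every value in $[0.001,0.012]$ as $q_t$ varies, and lies in this interval if $q_t=1/2$.
\item If two processes with terminal times at least $k+\ell$ have the same $h_t$ and the same mean for $t_0\leq t<k$, then
\[
|\E g(y(t_0))-\E g(\tilde y(t_0))|\leq C\|g\|_{C^2(Y)}(2/5)^{k-t_0}.
\]
\end{enumerate}
\end{lemma}

The proof is in the appendix. We fix $a_0$ so that the lemma applies and $Y$ lies in the open core. We can now conclude with the

\begin{proof}[Proof of Proposition~\ref{pr:control}]
Suppose a wide safe space exists, and take the cluster state $(G,\R_0^G)$ of Lemma~\ref{le:free}. Put $\beta:=11\gamma$, and choose a set $H\subset G$ of $\lfloor(1-\beta)N\rfloor$ \emph{free} units. All other units are \emph{passive}. For $s\in\R^H$, let $v(s)\in\R^G_0$ be the extension which is constant on $G\setminus H$. Then $|v(s)|\leq|s|/\gamma$.

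Fix $n_1=n_1(a)$ such that all compositions of $n_1$ positive branches map $Y$ into $V_\delta$. We run backward processes down to time $n_1$ and continue them by positive branches down to time $0$. To \emph{sample} a process with finitely many outcomes means to distribute the outcomes (sign sequences and terminal points) among the free units, with frequencies within $1/|H|$ of their probabilities.

We shall choose a small $\rho>0$, then a large $k$, and then a large $N$. The symbol $o(1)$ refers to $N\to\infty$ for fixed $\rho$ and $k$, and is uniform in all other data. In particular, averages over a sample differ from expectations by $o(1)$.

\smallskip
\emph{The target.} By Proposition~\ref{pr:cycle}, $z_0$ has a preimage $(\xi,\eta)\in V^2$. By \eqref{eq:Ucont} there is $\tau_1>0$, independent of $N$, such that every orbit in $X^N$ which visits $U_{(\xi,\eta)}(\tau_1)$ enters $U$.

At a terminal time $n$, to be fixed below, let $y(n)=\eta$ with probability $m/(1-\beta)$ and $y(n)=\xi$ otherwise. Put $p(n):=\xi$. For $t=n,n-1,\dots,n-\ell+1$ take $q_t=1/2$ and define
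\begin{equation}\label{eq:end}
h_{t-1}:=(1-\beta)\E y(t)+\beta p(t),\qquad p(t-1):=\iota^+_{h_{t-1}}(p(t)).
\end{equation}
The point $p(n-\ell)\in V$ depends on none of $n,k,N,\rho$. Let $n_2$ be given by Lemma~\ref{le:steer} for this point and $\rho$.

\smallskip
\emph{A reference orbit.} Sample the signs of the process $y^0$ with terminal time $k+\ell$, terminal point $1/2$ and all $q_t=1/2$. For any forcing, this defines points $y_i^0(0)\in V_\delta$, $i\in H$. Given $s\in[-\delta,\delta]^H$, use the forcing of $\Psi(v(s))$ and the corresponding function $\varphi_0$. Then $s\mapsto(\varphi_0^{-1}(y_i^0(0)))_{i\in H}$ is a continuous map of $[-\delta,\delta]^H$ to itself. Let $s^0$ be a fixed point. In the true orbit $\y^0:=\Psi(v(s^0))$, with forcing $h^0$, the free units form a sample of $y^0$. From now on $\varphi_t$ refers to this orbit.

\smallskip
\emph{A pseudo-orbit for $0\leq t\leq n$.} Put $h_t:=h_t^0$ for $t<k$. Continue with the values in $I$ which Lemma~\ref{le:steer} provides for the distribution of the passive units in $\y^0(k)$, and finish with the $\ell$ values from \eqref{eq:end}. This fixes $n$, and $k+\ell\leq n\leq k+n_2+\ell$. Let the passive units follow the $h$-orbits which agree with $\y^0$ up to time $k$. Using Lemma~\ref{le:process}b), choose the remaining $q_t$ in decreasing order of $t$ so that
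\begin{align*}
(1-\beta)\E y(t)+\frac1N\sum_{i\notin H}y_i(t)&=h_{t-1}&&(k<t\leq n-\ell),\\
\E y(t)&=\E y^0(t)&&(n_1\leq t\leq k).
\end{align*}
The first line can be solved because $h_{t-1}\in I$ and the passive term has modulus at most $0.0012$. Let the free units sample this process. We obtain a sequence $\y(t)$ in which all units follow $h$-orbits.

Put $D:=(2/5)^k+o(1)$. By Lemma~\ref{le:process}c),
\begin{equation}\label{eq:forget}
\Big|\frac1{|H|}\sum_{i\in H}\big(g(y_i(t))-g(y_i^0(t))\big)\Big|\leq CD\|g\|_{C^2}\qquad(0\leq t\leq n_1).
\end{equation}
Since $h_t=\bar y^0(t+1)$ for $t<k$, it follows from \eqref{eq:defect} and the choice of the $q_t$ that $e_t\leq CD$ for $0\leq t<n-\ell$. During the last $\ell$ steps, all but a fraction $\rho$ of the passive units are within $4^\ell\rho$ of $p(t)$. There $e_t\leq C\rho+o(1)$ by \eqref{eq:end}, and
\begin{equation}\label{eq:arrive}
\y(n)\in U_{(\xi,\eta)}(C\rho+o(1)).
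\end{equation}

\smallskip
\emph{Its past.} For $i\in H$ put $s_i:=\varphi_0^{-1}(y_i(0))$, and let $\bar s$ be the average of $s_i-s_i^0$. By \eqref{eq:forget}, $|\bar s|\leq CD$. Let $v:=v((s_i-\bar s)_{i\in H})$. This vector agrees with $v(s^0)$ outside $H$. For $t<0$ put
\[
y_i(t):=\varphi_t(s_i-\bar s)\quad(i\in H),\qquad y_i(t):=y_i^0(t)\quad(i\notin H).
\]
Then $\y(t)=\Psi(v)(t)+O(\lambda^{2t})$ as $t\to-\infty$.

The numbers $s_i-\bar s$ and $s_i^0$ have the same average. In the average of $\varphi_t(s_i-\bar s)-\varphi_t(s_i^0)$ we may therefore subtract from $\varphi_t$ its affine Taylor polynomial. What remains has $C^2$-norm at most $C\lambda^{2t}$ by Lemma~\ref{le:open}. So by \eqref{eq:forget} this average has modulus at most $CD\lambda^{2t}$, for all $t\leq0$. Together with \eqref{eq:defect}, and allowing for a jump of at most $2|\bar s|$ at time $0$, we obtain $e_t\leq CD\lambda^{2t}$ for $t<0$.

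\smallskip
\emph{Conclusion.} Letting the initial time in \eqref{eq:pseudo} tend to $-\infty$, we find
\[
|\Psi(v)(n)-\y(n)|\leq C2^nD+C\rho\leq C2^{n_2}(4/5)^k+C\rho+o(1).
\]
Choose $\rho$, which fixes $n_2$, then $k$, and then $N_0$, so that this estimate and \eqref{eq:arrive} give $\Psi(v)(n)\in U_{(\xi,\eta)}(\tau_1)$. These choices depend only on $a$ and $\e$. Thus $\Psi(v)$ enters $U$, although $v$ belongs to a safe space.
\end{proof}

\appendix
\section{A technical estimate}

\subsection{Proof of Lemma~\ref{le:process}}
We use the coordinate $\theta\in(0,\pi)$ given by $x=-\cos\theta$. As $(a,\e)\to(2,0)$, the branches $\iota_h^-$ and $\iota_h^+$ converge to $\theta/2$ and $\pi-\theta/2$, in $C^2$ on compact sets and uniformly in $h$.

\smallskip
a) Let $J_i:=[3^{-i},\pi-3^{-2\ell}]$ for $0\leq i<2\ell$. For $i<2\ell-1$, both limit branches map $J_i$ into the interior of $J_{i+1}$. The positive one maps $J_{2\ell-1}$ into the interior of $J_0$. These inclusions persist near $(2,0)$, and the terminal point lies in every $J_i$. Hence $y(t)\in J_i$ with $i\equiv\omega-t$, and we take $Y:=J_{2\ell-1}$.

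\smallskip
b) Phases for which the sign at time $t$ is fair contribute nothing to the mean. Therefore
\begin{equation}\label{eq:mean}
2\ell\,\E y(t)=\alpha_t+(2q_t-1)\alpha_t',
\end{equation}
where $\alpha_t$ and $\alpha_t'$ are the expectations of $\iota_{h_t}^+(y(t+1))$ given $\omega\equiv t$ and $\omega\equiv t-\ell$, respectively. For both phases the signs at times $t+1,\dots,t+\ell-1$ are fair. In the limit, $\alpha_t$ and $\alpha_t'$ are thus averages of Riemann sums with $2^{\ell-1}$ terms for $\frac1\pi\int_0^\pi\cos(\theta/2)\,d\theta=2/\pi$. So they lie in $[0.6,0.7]$ near $(2,0)$, which proves b).

\smallskip
c) Fix the phase, and let $\Lc_tg(y)$ be the expectation of $g(y(t))$ given $y(t+1)=y$. On the intervals $J_i$ use the seminorm $[g]:=\sup|g'|+\sup|g''|$, with derivatives in $\theta$. In the limit, each $\Lc_t$ multiplies $\sup|g'|$ by at most $1/2$ and $\sup|g''|$ by at most $1/4$. For a fair sign we have in addition
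\[
|(\Lc_tg)'(\theta)|=\tfrac14|g'(\theta/2)-g'(\pi-\theta/2)|\leq\tfrac\pi4\sup|g''| .
\]
Of any two consecutive signs, one is fair. Hence a product of $j$ consecutive operators has norm at most $8\cdot4^{-j}$ in the limit. Near $(2,0)$ its norm is at most $9\cdot4^{-j}$ for $j\leq8$. Since $9\cdot4^{-8}<3^{-8}$, it is then at most $9\cdot3^{-j}$ for all $j$.

Put $d_t:=|q_t-\tilde q_t|$. Replacing $q_t$ by $\tilde q_t$ changes $\Lc_tg$ by at most $\pi d_t[g]$, and only if $t\equiv\omega+\ell$. For $t_0\leq t\leq k$, telescoping gives
\begin{equation}\label{eq:tele}
\big|\E(g(y(t))\mid\omega)-\E(g(\tilde y(t))\mid\omega)\big|
\leq9\pi[g]\Big(3^{t-k}+\sum_{\substack{t\leq s<k\\ s\equiv\omega+\ell}}3^{t-s}d_s\Big).
\end{equation}
As the means agree, \eqref{eq:mean} implies $1.2\,d_t\leq|\alpha_t-\tilde\alpha_t|+|\alpha_t'-\tilde\alpha_t'|$ for $t_0\leq t<k$. Apply \eqref{eq:tele} at time $t+1$ to the real-valued function $g=\iota^+_{h_t}$. It is close to $\cos(\theta/2)$, so that $[g]\leq1$, and for the two relevant phases only $s\geq t+\ell$ occur. We obtain
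\[
d_t\leq150\Big(3^{t-k}+\sum_{t+\ell\leq s<k}3^{t-s}d_s\Big).
\]
Since $150\sum_{j\geq50}(5/6)^j<1/2$, downward induction yields $d_t\leq300\,(2/5)^{k-t}$. Inserting this in \eqref{eq:tele} and averaging over $\omega$ proves c).\qed

\end{document}
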